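\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=150mm,top=30mm,bottom=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SDiff}{SDiff}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title[The local two-point problem for the Euler equations]{The local two-point problem for the three-dimensional Euler equations}
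\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two-point problem of hydrodynamics asks which volume-preserving diffeomorphisms are time-one maps of smooth solutions of the Euler equations. Those close to the identity are~\cite{EM70}. Much less is known far from the identity, where in dimension three shortest paths may fail to exist~\cite{Shn85}. We solve the local form of the problem in $\R^3$. More precisely, we show that every orientation and volume preserving diffeomorphism of $\R^3$ coincides, on any given compact set, with the time-one map of a smooth solution whose initial velocity has compact support. There is no external force, no smallness or symmetry is assumed, and the equality is exact. The proof uses the strain of a large-scale Beltrami flow to activate, one at a time, a finite family of distant jets, each of which shears the given region. The remaining error is removed by a fixed point argument.
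\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In their survey of open problems in geometric hydrodynamics, Khesin, Misio\l ek and Shnirelman write~\cite[Section~5.2]{KMS23}:
\begin{quote}
``Although two-point boundary value problems in hydrodynamics are no less fundamental than the Cauchy problem they have not received as much attention.''
\end{quote}

The velocity $u$ of an ideal fluid and the positions $X_t$ of its particles satisfy
\begin{equation}\label{eq:euler}
\partial_t u+u\cdot\nabla u=-\nabla p,\qquad \dv u=0,\qquad \dot X_t=u(t,X_t),\qquad X_0=\id .
\end{equation}
In the Cauchy problem one prescribes $u(0)$. In the two-point problem one prescribes the final configuration $X_1$, and $u(0)$ is the unknown. In this paper we show that, on bounded parts of a fluid filling $\R^3$, the equations impose no restriction on $X_1$ other than the preservation of volume and orientation.

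\subsection{The two-point problem.}
Arnold~\cite{Arn66} observed that $t\mapsto X_t$ is a geodesic of the $L^2$ metric on the group of volume-preserving diffeomorphisms. Thus $u(0)\mapsto X_1$ is an exponential map, and the problem is to describe its image. Ebin and Marsden~\cite{EM70} proved that, on a compact manifold, the image contains a neighborhood of the identity in a Sobolev topology; see~\cite{Can75} for the whole space. The problem in the large is stated for surfaces in~\cite{KMS23}, and a recent account is given by Drivas, Heslin and Misio\l ek~\cite{DHM26}.

In dimension three the natural approaches meet specific obstacles. Shnirelman~\cite{Shn85} found configurations which are not joined to the identity by a shortest path. Brenier's relaxation~\cite{Bre89} has minimizers, but they need not be flows of maps. The exponential map is not Fredholm~\cite{EMP06}. Finally, there is no global existence theorem, so one has to show that the solution lives long enough to produce a large deformation.

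We use the following terminology.

\begin{defn}
$\SDiff(\R^3)$ is the group of $C^\infty$ diffeomorphisms $\varphi$ of $\R^3$ with $\det D\varphi=1$. A \emph{smooth solution} on $[0,T]$ is a solution $u$ of~\eqref{eq:euler} which belongs to $C([0,T];H^k(\R^3))$ for every $k$.
\end{defn}

Our result is the following.

\begin{thm}\label{thm:intro}
For every $\varphi\in\SDiff(\R^3)$ and every compact set $K\subset\R^3$ there is a smooth solution on $[0,1]$, with $u(0)\in C_c^\infty(\R^3)$, such that $X_1=\varphi$ on $K$.
\end{thm}

It is a particular case of Theorem~\ref{thm:main}. Since $X_1$ always belongs to $\SDiff(\R^3)$, it identifies all the restrictions of time-one maps to compact sets. In particular, the image of the exponential map is dense in $\SDiff(\R^3)$ for the topology of $C^\infty$ convergence on compact sets. To our knowledge, this approximate statement was not known either.

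We stress that Theorem~\ref{thm:intro} does not decide the global problem, in which $X_1$ is prescribed everywhere or the fluid fills a given bounded vessel. We have no control of $X_1$ far from $K$, the set $X_t(K)$ may travel far at intermediate times, and we do not claim that the geodesic is minimizing.

\subsection{Lagrangian control and universality.}
The closest results act on the fluid from outside. Glass and Horsin~\cite{GH12} use boundary controls to carry a contractible region of a three-dimensional ideal fluid approximately onto another one of the same volume. They also note that exact control fails when the initial velocity is given. Nersesyan~\cite{Ner15} approximates volume-preserving diffeomorphisms of $\mathbb T^3$ by flow maps of the Navier--Stokes equations with a finite-dimensional force. For unforced flows, Berger, Florio and Peralta-Salas~\cite{BFP23} constructed steady solutions on $\R^3$ whose Poincar\'e maps approximate, after renormalization, every conservative map of the disk. These solutions have infinite energy, and the maps that they approximate are two-dimensional.

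\subsection{Rapid distortion and shears.}
We perturb a reference solution of very large scale. Near one of its trajectories, it deforms the fluid by a linear map $M(t)$. In coordinates that follow it, the perturbation solves the Euler equations for the metric $M(t)^\top M(t)$. This is the setting of rapid distortion theory~\cite{BP54}, and amplification by a strain of larger scale also appears in recent constructions of singularities~\cite{CMZ23,ABC26}. We use $M(t)$ as a control. As in Coron's return method~\cite{Cor96}, the reference solution undoes its own effect on the region at the final time. It is built from a Beltrami field close to a harmonic one, a device of Enciso and Peralta-Salas~\cite{EPS15}, which we cut off as Ciampa and Luc\`a do in~\cite{CL23}.

The perturbation consists of long straight jets, which are truncated versions of the Mikado flows of~\cite{DS17}. They lie far from $K$ and are almost steady. A strong compression along one jet brings it close to the region, which it then shears. Jets of different lengths respond to different compressions, so they can be activated in a prescribed order. The density of compositions of shears goes back to Anders\'en~\cite{And90} and, for symplectic maps, to Turaev~\cite{Tur03}. It is used for other control problems on groups of diffeomorphisms in~\cite{KPS25}.

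\subsection{From approximation to equality.}
Before the jets act, we let a weak velocity field supported near $K$ evolve for a long time. It produces a small displacement which can be chosen freely, and we choose it so as to cancel the error. To obtain a $C^\infty$ solution we need estimates whose leading constant does not depend on the number of derivatives. We derive them from the Cauchy invariants. Related uses of the conservation of vorticity appear in~\cite{EMP06} and in Heslin's work on the regularity of the two-point problem~\cite{Hes23}.

\subsection{Organization of the article.}
Section~\ref{sec:main} states the intermediate theorems and the main result. Section~\ref{sec:stability} contains the energy estimates. The reference solutions are constructed in Section~\ref{sec:reference} and the jets in Section~\ref{sec:jets}. Derivatives of high order are estimated in Section~\ref{sec:high}, and the fixed point is found in Section~\ref{sec:fixed}. Appendix~\ref{app} recalls the facts on shears that we need.

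\section{Main results}\label{sec:main}

\subsection{Notation}
We fix $s=6$. Let $\Omega_r$ be the open ball of radius $r$ centered at the origin, and let $\PP$ be the Leray projector. We write $\|f\|_k^2=\sum_{j\le k}\|\nabla^jf\|_{L^2(\R^3)}^2$, and $\|f\|_{k,\Omega}$ for the same norm on $\Omega$. The norm of the sum space $W^{k,\infty}+H^k$ is denoted by $|f|_k$, and $H^\infty=\bigcap_kH^k$. Matrices carry the operator norm. The letter $C$, without subscript, denotes absolute constants.

A map $\Phi\in\SDiff(\R^3)$ acts on vector fields in two ways,
\[
\Phi_*w=(D\Phi\,w)\circ\Phi^{-1},\qquad \Phi_\sharp a=(D\Phi^{-\top}a)\circ\Phi^{-1},
\]
and $\curl\Phi_\sharp a=\Phi_*\curl a$. If $\Phi_t$ is the flow of $w$, Cartan's formula shows that $\sigma=\Phi_{t\sharp}a$ satisfies
\begin{equation}\label{eq:cartan}
\partial_t\sigma+\curl\sigma\times w=-\nabla(\sigma\cdot w).
\end{equation}

\subsection{The Euler equations in the coordinates of a reference flow}
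Let $B$ be a field of symmetric matrices on $\R^3$, uniformly positive and bounded with all its derivatives. For $a\in L^2$ we define
\[
\TT_Ba=B(a-\nabla\pi),\qquad\text{where $\nabla\pi\in L^2$ is determined by }\dv\TT_Ba=0 .
\]
By elliptic regularity, $\TT_B$ is bounded on each $H^k$, with a norm controlled by the lower bound and the $W^{k,\infty}$ norm of $B$. It vanishes on gradients, and
\begin{equation}\label{eq:TB}
\TT_B(B^{-1}z)=z\qquad\text{if }\dv z=0 .
\end{equation}
If $B$ is constant, $\TT_B$ is the Fourier multiplier $B-B\xi(B\xi)^\top/(\xi\cdot B\xi)$, and its norm is at most $|B|$.

\begin{defn}
A \emph{pair of coefficients} $(B,\varpi)$ consists of a family $B(t)$ of fields as above, uniformly positive and piecewise continuous in $t$ with values in every $W^{k,\infty}$, and of a time-independent divergence-free field $\varpi$ which belongs to every $W^{k,\infty}$. A set of pairs is \emph{bounded} if all these bounds are uniform on it.
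\end{defn}

To such a pair we associate the equation
\begin{equation}\label{eq:model}
\partial_ta+\PP\big((\varpi+\curl a)\times w\big)=0,\qquad w=\TT_{B(t)}a,\qquad \dv a=0 .
\end{equation}
Solutions are understood to be continuous with values in $H^\infty$. We call $w$ the \emph{velocity} of the solution, and denote its flow by $Y_t$. For the pair $(I,0)$, equation~\eqref{eq:model} is the Euler equation.

\begin{prop}\label{prop:transfer}
Let $U$ be a smooth solution on $[0,T]$ with flow $\Phi_t$, and let $a$ solve~\eqref{eq:model} on $[0,T]$ with
\[
B(t)=(D\Phi_t^\top D\Phi_t)^{-1},\qquad \varpi=\curl U(0).
\]
Then $u=U+\Phi_{t*}w$ is a smooth solution. Its initial value is $U(0)+a(0)$ and its flow is $\Phi_t\circ Y_t$.
\end{prop}

\begin{proof}
The field $u$ is divergence-free and continuous with values in $H^\infty$, and the last two claims are clear. We have $\Phi_{t*}w=\Phi_{t\sharp}(B^{-1}w)$ and $\curl(B^{-1}w)=\curl a$. Since $\curl U=\Phi_{t*}\varpi$, it follows that $\curl u=\Phi_{t*}(\varpi+\curl a)$. The curl of~\eqref{eq:model} says that $\varpi+\curl a$ is transported by $Y_t$. Hence $\curl u$ is transported by the flow of $u$, which is the vorticity form of~\eqref{eq:euler}.
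\end{proof}

\subsection{Reference flows with prescribed deformation}
If $U$ is a smooth solution, so is $RU(t,x/R)$. As $R\to\infty$, its coefficients converge locally to the values at the origin of those of $U$. The next theorem, proved in Section~\ref{sec:reference}, shows that we can prescribe these values.

\begin{thm}\label{thm:reference}
Let $M(t)$, $t\in[0,T]$, be a smooth path of positive diagonal matrices with $\det M=1$ and $M(0)=I$, and let $\eta>0$. There is a smooth solution $U$ on $[0,T]$, with $U(0)\in C_c^\infty$, whose flow satisfies
\[
\Phi_T(0)=0,\qquad \|D\Phi_t(0)-M(t)\|_{C^1([0,T])}<\eta,\qquad |\curl U(0,0)|<\eta .
\]
\end{thm}

\subsection{The equation with a time-dependent flat metric}
We are thus led to~\eqref{eq:model} with $\varpi=0$ and $B$ diagonal and independent of the point. Let
\[
\VV_\rho=\{v\in C^\infty(\R^3;\R^3):\ \supp v\subset\overline{\Omega}_2,\ \dv v=0,\ \|v\|_s\le\rho\}.
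\]
The elements of $\VV_\rho$ will be the corrections. The following theorem is proved in Section~\ref{sec:jets}.

\begin{thm}\label{thm:model}
There is an absolute constant $\rho_0>0$ with the following property. Let $0<\rho\le\rho_0$ and $\varphi\in\SDiff(\R^3)$. Then there exist
\begin{itemize}
\item times $1\le\Lambda<T$,
\item a piecewise constant path $B(t)$, $t\in[0,T]$, of positive diagonal matrices of determinant one, with $B=I$ on $[0,\Lambda]$,
\item a divergence-free field $A\in C_c^\infty$ which vanishes on $\Omega_5$,
\end{itemize}
such that, for all $v\in\VV_\rho$, the solution of~\eqref{eq:model} with coefficients $(B,0)$ and $a(0)=A+v/\Lambda$ exists on $[0,T]$. It is bounded in $H^s$ uniformly in $v$, and
\begin{align}
&\|Y_t-\id\|_{s,\Omega_3}\le C\rho\quad\text{for }t\le\Lambda,\label{eq:Ma}\\
&\|\varphi^{-1}\circ Y_T-\id-v\|_{s,\Omega_3}\le C\rho^2,\label{eq:Mb}\\
&\int_\Lambda^T|B(t)|\,\sup_{\Omega_3}|(DY_t)^{-1}|^2\,dt\le\rho\Lambda .\label{eq:Mc}
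\end{align}
\end{thm}

\subsection{Exact realization}
Estimate~\eqref{eq:Mb} controls the error in one Sobolev norm. For the higher derivatives we use the seminorms
\[
[f]_k=\max_{|\kappa|=k-1}\|\nabla\partial^\kappa f\|_{0,\Omega_2}
\]
and the next result, proved in Section~\ref{sec:high}. Its point is that the constant in front of $[v]_k$ does not depend on $k$.

\begin{thm}\label{thm:high}
Let $\varphi\in\SDiff(\R^3)$, $1\le\Lambda<T$ and $v\in\VV_\rho$. Let $u$ be a smooth solution on $[0,T]$, with flow $X_t$, and write $u(0)=\bar u+v/\Lambda$ and $F=\varphi^{-1}\circ X_T-\id$. Assume that, for some $\delta\le1/10$,
\begin{equation}\label{eq:hyp}
\begin{gathered}
\sup_{t\le\Lambda}\sup_{\Omega_3}|DX_t-I|\le\delta,\qquad \sup_{\Omega_3}|DF|\le\delta,\\
\sup_{\Omega_3}|\curl u(0)|\le\frac{\delta}{\Lambda},\qquad
\int_\Lambda^T\sup_{\Omega_3}|(DX_t)^{-1}|^2\,dt\le\delta\Lambda .
\end{gathered}
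\end{equation}
Then, for every $k\ge s+1$,
\[
[F-v]_k\le C\delta\,[v]_k+C_k ,
\]
where $C_k$ depends only on $k,\varphi,\Lambda,T$ and an upper bound for
\[
\NN_k=\sup_t\|DX_t\|_{k-2,\Omega_3}+\int_0^T\|D\dot X_t\|_{k-2,\Omega_3}\,dt+|X_T(0)|+\|v\|_{k-1}+\|\curl\bar u\|_{k-1,\Omega_3}.
\]
\end{thm}

In Section~\ref{sec:fixed} we combine the three theorems to obtain our main result.

\begin{thm}[Main Result]\label{thm:main}
Let $Q\subset\R^3$ be an open ball, let $\varphi\colon Q\to\R^3$ be a $C^\infty$ embedding with $\det D\varphi=1$, and let $K\subset Q$ be compact. There is a divergence-free field $u_0\in C_c^\infty(\R^3)$ such that the Euler equations have a smooth solution on $[0,1]$ with $u(0)=u_0$, and $X_1=\varphi$ on $K$.
\end{thm}

\section{Stability and dependence on the coefficients}\label{sec:stability}

\subsection{Energy estimates}
Let $k\ge s$, and let $b$, $w$, $f$ be divergence-free fields with $\partial_tb+\PP(\curl b\times w)=f$. The field $\zeta=\curl b$ satisfies
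\[
\partial_t\zeta+w\cdot\nabla\zeta=\zeta\cdot\nabla w+\curl f,
\]
and $\|b\|_k^2=\|b\|_0^2+\|\zeta\|_{k-1}^2$. The usual product and commutator estimates therefore give
\begin{equation}\label{eq:energy}
\frac{d}{dt}\|b\|_k\le C_k|w|_k\|b\|_k+\|f\|_k .
\end{equation}
For a solution of~\eqref{eq:model}, the same computation with Moser's inequalities, together with the boundedness of $\TT_B$, gives
\begin{equation}\label{eq:tame}
\frac{d}{dt}\|a\|_k\le C_k'(1+\|a\|_s)\|a\|_k ,
\end{equation}
with $C_k'$ uniform on bounded sets of coefficients. These estimates are not affected by a sharp cutoff in frequency. Hence the energy method applies as it does for the Euler equations~\cite[Chapter~3]{MB02}. Each divergence-free datum in $H^\infty$ has a unique local solution, which continues as long as $\|a\|_s$ stays bounded.

\begin{lem}\label{lem:stability}
Let $k\ge s$ and let $(B,\varpi)$ be a pair of coefficients on $[t_0,t_1]$. Let $\alpha$ be continuous and piecewise $C^1$ with values in $H^\infty$, not necessarily divergence-free, and define its residual by
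\[
e=\PP\big(\partial_t\alpha+(\varpi+\curl\alpha)\times\TT_B\alpha\big).
\]
Assume that $\|\TT_B\|_{H^k\to H^k}$, $|\varpi|_k$, $|\curl\alpha|_k$ and $|\TT_B\alpha|_k$ are at most $C_0$. There is a constant $C_1$, depending only on $k$, $C_0$ and $t_1-t_0$, such that if
\[
d=\|a(t_0)-\PP\alpha(t_0)\|_k+\int_{t_0}^{t_1}\|e\|_k\,dt\le 1/C_1 ,
\]
then the solution $a$ of~\eqref{eq:model} exists on $[t_0,t_1]$ and $\|a-\PP\alpha\|_k\le C_1d$.
\end{lem}

\begin{proof}
Let $b=a-\PP\alpha$. Since $\TT_B$ vanishes on gradients, $w=\TT_B\alpha+\TT_Bb$, and
\[
\partial_tb+\PP(\curl b\times w)=-\PP\big((\varpi+\curl\alpha)\times\TT_Bb\big)-e .
\]
By~\eqref{eq:energy}, as long as $\|b\|_k\le1$ we have $\frac{d}{dt}\|b\|_k\le C_{k,C_0}\|b\|_k+\|e\|_k$. Gronwall's inequality and a continuity argument finish the proof.
\end{proof}

Note that $C_1$ does not depend on the $L^2$ norm of $\alpha$, which will be very large in the applications.

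\subsection{Convergence of the coefficients}

\begin{lem}\label{lem:convergence}
Let $(B_n,\varpi_n)$ be a bounded sequence of coefficients on $[0,T]$, and let $(B,\varpi)$ be another pair. Assume that $\varpi_n\to\varpi$ and, for almost every $t$, $B_n(t)\to B(t)$ in $C^\infty_\loc$. Let $\mathcal A\subset H^\infty$ be a set of initial data, bounded in $H^{s+1}$ and precompact in $H^s$, whose solutions for $(B,\varpi)$ exist on $[0,T]$ and are uniformly bounded in $H^s$. Then, for $n$ large, their solutions for $(B_n,\varpi_n)$ exist on $[0,T]$ and, uniformly on $\mathcal A$,
\[
\sup_t\|a_n-a\|_s+\int_0^T\|w_n-w\|_s\,dt\longrightarrow0 .
\]
\end{lem}

\begin{proof}
By~\eqref{eq:tame}, the solutions $a$ are uniformly bounded in $H^{s+1}$. By Lemma~\ref{lem:stability}, they depend on the data in a uniformly continuous way in $H^s$. So the set of all their values is precompact in $H^s$.

Since $a-B^{-1}\TT_Ba$ is a gradient, \eqref{eq:TB} gives
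\[
\TT_{B_n}a-\TT_Ba=\TT_{B_n}\big((B^{-1}-B_n^{-1})\TT_Ba\big).
\]
If a sequence of functions is bounded in $W^{s,\infty}$ and tends to zero in $C^\infty_\loc$, the corresponding multiplication operators tend to zero uniformly on precompact subsets of $H^s$. Hence the same is true of $\TT_{B_n(t)}-\TT_{B(t)}$, for almost every $t$. The residual of $a$ for the pair $(B_n,\varpi_n)$ is
\[
\PP\big((\varpi_n+\curl a)\times(\TT_{B_n}-\TT_B)a+(\varpi_n-\varpi)\times\TT_Ba\big).
\]
By dominated convergence it tends to zero in $L^1(0,T;H^s)$, uniformly on $\mathcal A$. Lemma~\ref{lem:stability} gives the convergence of $a_n$, and that of $w_n$ follows.
\end{proof}

\subsection{Flows}
We record two standard consequences of the chain rule, the Sobolev inequalities and Gronwall's inequality (see for instance~\cite{BB74}). Let $w$ and $\tilde w$ be smooth divergence-free fields with flows $Y_t$ and $\tilde Y_t$. Let $\Omega$ be a ball, and let $\Omega'$ be a ball containing the unit neighborhood of all the sets $Y_t(\Omega)$.
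\begin{itemize}
\item[(F1)] For $k\ge s$, one has $\|f\circ Y_t\|_{k,\Omega}\le C_w\|f\|_{k,\Omega'}$, and hence $\|Y_t-\id\|_{k,\Omega}\le C_w\int\|w\|_{k,\Omega'}\,dt$. The constant depends only on $k$, the balls, and a bound for this integral.
\item[(F2)] One has $\|\tilde Y_t-Y_t\|_{s,\Omega}\le C_w'\int\|\tilde w-w\|_{s,\Omega'}\,dt$ whenever the right side is at most one. The constant depends only on the balls and a bound for $\int\|w\|_{s+1,\Omega'}\,dt$.
\end{itemize}

\section{Euler flows with prescribed deformation along a trajectory}\label{sec:reference}

This section is devoted to the proof of Theorem~\ref{thm:reference}. We first find a steady solution of infinite energy, and then we truncate it.

\subsection{A steady flow}

\begin{lem}\label{lem:beltrami}
Let $M$ and $\eta$ be as in Theorem~\ref{thm:reference}. There are $\lambda>0$ and a field $\bb$ with $\curl\bb=\lambda\bb$, which is $\mathcal O(1/|x|)$ together with all its derivatives, such that $|\curl\bb(0)|<\eta$ and its flow $\Theta_t$ satisfies $\|D\Theta_t(0)-M(t)\|_{C^1([0,T])}<\eta$.
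\end{lem}

\begin{proof}
\emph{First step. A potential flow.} Write $M=\diag(m_1,m_2,m_3)$ and $\gamma(t)=\int_0^tm_1$. Since $\dot\gamma>0$, there are smooth functions $P$ and $q$ on $\R$ with
\[
P'(\gamma(t))=m_1(t),\qquad q(\gamma(t))=\frac12\Big(\frac{\dot m_2}{m_2}-\frac{\dot m_3}{m_3}\Big)(t).
\]
As $m_1m_2m_3=1$, we have
\begin{equation}\label{eq:axis}
\dot\gamma=P'(\gamma),\qquad \dot M=\diag\big(P'',\,-\tfrac12P''+q,\,-\tfrac12P''-q\big)(\gamma)\,M .
\end{equation}
Replace $P$ and $q$ by polynomials which are $C^2$-close to them near $[0,\gamma(T)]$, and set
\[
h=\sum_{j\ge0}\Big(-\frac{x_2^2+x_3^2}{4}\Big)^j\left(\frac{P^{(2j)}(x_1)}{(j!)^2}+\frac{(x_2^2-x_3^2)\,q^{(2j)}(x_1)}{j!\,(j+2)!}\right).
\]
This is a harmonic polynomial. On the $x_1$ axis, its gradient is $P'e_1$ and its Hessian is the diagonal matrix in~\eqref{eq:axis}. So the differential at the origin of the flow of $\nabla h$ is as close to $M$ in $C^1([0,T])$ as we wish.

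\emph{Second step. A Beltrami field.} It is enough to approximate $\nabla h$ in $C^\infty_\loc$ by Beltrami fields with $\lambda\to0$ and the stated decay. By linearity we may assume that $h$ is homogeneous of degree $l\ge1$. Let $J(r)$ be the multiple of $r^{-l}j_l(r)$ with $J(0)=1$, where $j_l$ is the spherical Bessel function. Following~\cite{CK57}, set
\[
z=J(\lambda|x|)\,\nabla h\times x,\qquad \bb=\frac{\curl z+\lambda z}{l+1}.
\]
The components of $\nabla h\times x$ are homogeneous harmonic polynomials of degree $l$. Hence $\Delta z=-\lambda^2z$, and $z$ is $\mathcal O(1/|x|)$ with all its derivatives. Since $\dv z=0$, we get $\curl\bb=\lambda\bb$. Finally, $\curl(\nabla h\times x)=(l+1)\nabla h$, so $\bb\to\nabla h$ as $\lambda\to0$.
\end{proof}

\subsection{Truncation and return to the origin}

\begin{proof}[Proof of Theorem~\ref{thm:reference}]
Fix $\bb$ as in Lemma~\ref{lem:beltrami} and $\chi\in C_c^\infty(\Omega_2)$ with $\chi=1$ on $\Omega_1$. For $L\ge1$, let $\bb_L=\lambda^{-1}\curl(\chi(\cdot/L)\bb)$. The field $\curl\bb_L-\lambda\bb_L$ is supported in $L\le|x|\le2L$, where it is $\mathcal O(L^{-2})$ with all its derivatives. Therefore
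\begin{equation}\label{eq:trunc}
\|\curl\bb_L\times\bb_L\|_s=\mathcal O(L^{-3/2}).
\end{equation}

To bring the trajectory back we add an almost uniform stream. Let $c$ range over the closed unit ball centered at $c_0=-\Theta_T(0)/T$. Let $G^c$ be the local smooth solution with initial value $\frac12\curl(\chi\,c\times x)$, which equals $c$ on $\Omega_1$. Its time of existence and its bounds are uniform in $c$. For $L'$ large, $G(t,x)=G^c(t/L',x/L')$ is a smooth solution on $[0,T]$, and $G\to c$ in $C^\infty_\loc$ as $L'\to\infty$, uniformly in $t$ and $c$.

Put $\beta(t,x)=\bb_L(x-ct)$ and $\alpha=G+\beta$. The $W^{s+1,\infty}$ norm of $\alpha$ is bounded independently of $c$, $L$ and $L'$. Since $\partial_t\beta+\curl\beta\times c$ is a gradient, the residual of $\alpha$ for the pair $(I,0)$ is
\[
\PP\big(\curl\beta\times\beta+\curl\beta\times(G-c)+\curl G\times\beta\big).
\]
By~\eqref{eq:trunc}, it is arbitrarily small in $H^s$ if $L$ is large and $L'$ is large depending on $L$. By Lemma~\ref{lem:stability}, the solution $U^c$ with initial value $\alpha(0)\in C_c^\infty$ exists on $[0,T]$ and depends continuously on $c$. On any fixed ball it is arbitrarily $C^3$-close to $c+\bb(x-ct)$, whose flow is $\Theta_t+ct$. This gives the two inequalities of the theorem for every $c$. Moreover, the position at time $T$ of the particle that starts at the origin is a continuous function of $c$, uniformly close to $T(c-c_0)$. By Brouwer's theorem it vanishes for some $c$.
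\end{proof}

\section{Shears produced by distant jets}\label{sec:jets}

In this section we prove Theorem~\ref{thm:model}. A \emph{shear} is a map $x\mapsto x+f(x)e_i$, where $f$ is smooth and does not depend on $x_i$.

\subsection{A single jet}\label{sec:onejet}
Fix $i\in\{1,2,3\}$, and let $\nabla'$ and $\Delta'$ be the gradient and the Laplacian in the other two variables. Given $h\in C_c^\infty(\{x_i>1\})$, we define
\[
g=\Delta'h,\qquad V=\PP(ge_i),\qquad f=V_i|_{x_i=0}.
\]
We call $f$, and the shear $x\mapsto x+fe_i$, \emph{admissible}.

\begin{lem}\label{lem:runge}
The admissible functions are dense in $C^\infty(\R^2)$.
\end{lem}

\begin{proof}
They form a linear subspace, and $V_i=\Delta^{-1}(\Delta')^2h$. Let $\mu$ be a compactly supported distribution on $\R^2$ which annihilates this subspace. Then the Newtonian potential of $(\Delta')^2\mu\otimes\delta(x_i)$ vanishes for $x_i>1$. Its Fourier transform in the other two variables is $-\frac12|\xi|^3e^{-|\xi|x_i}\hat\mu(\xi)$. Hence $\mu=0$, and the Hahn--Banach theorem applies.
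\end{proof}

For $0<\eps\le1$, let $E$ be the diagonal matrix with entry $\eps$ in position $i$ and $1$ elsewhere. We define the \emph{jet} $A_\eps$, a divergence-free version $\tilde A_\eps$ of it, the matrix $B_\eps$ that activates it, and a field $W_\eps$, by
\[
A_\eps=(ge_i)\circ E,\qquad \tilde A_\eps=(ge_i-\eps\nabla'\partial_ih)\circ E,\qquad B_\eps=\eps^2E^{-2},\qquad W_\eps=\eps E^{-1}\,V\circ E .
\]
The fields $A_\eps$ and $\tilde A_\eps$ have compact support in $\{x_i>1/\eps\}$. The three fields are bounded in every $W^{k,\infty}$, uniformly in $\eps$. Moreover, $\dv W_\eps=0$, and $W_\eps\to fe_i$ in $C^\infty_\loc$ as $\eps\to0$. Let $\Psi_\tau$ be the flow of $W_\eps$.

\begin{lem}\label{lem:jet}
For every $k$, the following holds as $\eps\to0$.
\begin{enumerate}
\item $\|\tilde A_\eps-A_\eps\|_k$, $\|A_\eps\cdot\nabla A_\eps\|_k$ and $\|\tilde A_\eps\cdot\nabla\tilde A_\eps\|_k$ are $\mathcal O(\eps^{1/2})$.
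\item If $B$ is a fixed positive diagonal matrix, then $\|\TT_BA_\eps-B_{ii}A_\eps\|_k\to0$.
\item $\|\TT_{B_\eps}\Psi_{\tau\sharp}A_\eps-W_\eps\|_k=\mathcal O(\eps^{1/2})$, uniformly in $\tau\in[0,1]$.
\item The operators $\TT_{B_\eps}$ have norm at most one, and they tend to zero uniformly on precompact subsets of $H^k$.
\end{enumerate}
\end{lem}

\begin{proof}
We use repeatedly that $\|z\circ E\|_k\le\eps^{-1/2}\|z\|_k$. This gives (1), because $A_\eps\cdot\nabla A_\eps=\eps(g\,\partial_ig\,e_i)\circ E$. For (2), identity~\eqref{eq:TB} gives $\TT_B(B_{ii}B^{-1}\tilde A_\eps)=B_{ii}\tilde A_\eps$, while $B_{ii}B^{-1}A_\eps=A_\eps$. So (2) follows from (1).

For any field $z\in L^2$, the definition of $\TT_{B_\eps}$ gives
\[
\TT_{B_\eps}(\eps^{-1}E\,z\circ E)=\eps E^{-1}(\PP z)\circ E .
\]
If $\Xi_t$ is the flow of $V$, then $\Psi_\tau=E^{-1}\circ\Xi_{\eps\tau}\circ E$. Hence $\Psi_{\tau\sharp}A_\eps=\eps^{-1}E\,z\circ E$ with $z=\Xi_{\eps\tau\sharp}(ge_i)$. Since $\|z-ge_i\|_k=\mathcal O(\eps)$ and $|\eps E^{-1}|=1$, we obtain (3).

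Finally, $|B_\eps|=1$ and $B_\eps\to e_ie_i^\top$. So the symbol of $\TT_{B_\eps}$ tends to zero at every $\xi$ with $\xi_i\neq0$, and (4) follows by dominated convergence.
\end{proof}

\subsection{Choice of the jets}
By Lemmas~\ref{lem:shears} and~\ref{lem:runge}, there are admissible shears $S_j(x)=x+f_j(x)e_{i_j}$, $1\le j\le N$, such that $S=S_N\circ\dots\circ S_1$ satisfies
\begin{equation}\label{eq:S}
\|\varphi^{-1}\circ S-\id\|_{s,\Omega_4}\le\rho^2/2 .
\end{equation}
We fix them, together with the functions $h_j$ that define them. Next we will choose $\Lambda\ge1$, depending only on these data, $\varphi$ and $\rho$. Last, we will choose parameters $\eps_1,\dots,\eps_N$. We write $o(1)$ for a quantity that can be made arbitrarily small, uniformly in $t$ and in $v\in\VV_\rho$, by taking $\eps_1$ small, then $\eps_2$ small depending on $\eps_1$, and so on.

Let $A_j$, $\tilde A_j$, $B_j$, $W_j$ and $\Psi^j$ be the objects of Section~\ref{sec:onejet} associated with $(i_j,h_j,\eps_j)$. We set
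\[
A=\sum_{j=1}^N\tilde A_j,\qquad T=\Lambda+N,\qquad
B(t)=\begin{cases}I,&0\le t\le\Lambda,\\ B_j,&\Lambda+j-1<t\le\Lambda+j.\end{cases}
\]
The jets have disjoint supports, all outside $\Omega_{1/\eps_1}$. By Lemma~\ref{lem:jet},
\begin{equation}\label{eq:steady}
\|A\cdot\nabla A\|_s=o(1).
\end{equation}

The matrices $B_j$ do not have determinant one. This is harmless, because $\TT_{cB}=c\TT_B$. If we multiply $B_j$ by $\eps_j^{-4/3}$ and shorten its time interval by the same factor, the solutions are only reparametrized, and \eqref{eq:Ma}--\eqref{eq:Mc} do not change. So it is enough to prove the conclusions for the path above.

\subsection{The interval $[0,\Lambda]$}

\begin{lem}\label{lem:long}
Let $\rho_0$ be small enough and fix $\Lambda\ge1$. If $\eps_1,\dots,\eps_N$ are successively small enough, then for all $v\in\VV_\rho$ the solution exists on $[0,\Lambda]$, satisfies~\eqref{eq:Ma}, and
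\[
\|a(t)-A\|_s\le3\rho/\Lambda,\qquad \|Y_\Lambda-\id-v\|_{s,\Omega_3}\le C\rho^2 .
\]
\end{lem}

\begin{proof}
On this interval $a=w$ solves the Euler equations. We separate the vorticity that comes from $v$ by setting
\[
a_1=\Lambda^{-1}\PP(Y_{t\sharp}v),\qquad b=a-A-a_1,\qquad z=a_1+b .
\]
Then $a_1(0)=v/\Lambda$ and $b(0)=0$, and $\curl a_1$ is supported in $Y_t(\overline\Omega_2)$. By~\eqref{eq:cartan},
\begin{align}
\partial_ta_1+\PP(\curl a_1\times a)&=0,\label{eq:a1}\\
\partial_tb+\PP(\curl b\times a)&=-\PP(\curl A\times z+A\cdot\nabla A).\label{eq:b}
\end{align}

Consider the maximal initial subinterval of $[0,\Lambda]$ on which the solution exists and $\|a_1\|_s+\|b\|_s\le3\rho/\Lambda$. On it, the particles of $\Omega_3$ move by at most $C\rho<1$, because $A$ vanishes on $\Omega_5$. Hence $\curl a_1$ is supported in $\Omega_3$, and $a$ can be replaced by $z$ in~\eqref{eq:a1}. By~\eqref{eq:energy},
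\[
\|a_1\|_s\le e^{C\rho}\rho/\Lambda\le2\rho/\Lambda .
\]
By the Biot--Savart law, the derivatives of $a_1$ of order at most $s$ are bounded by $C|x|^{-2}$ outside $\Omega_4$. So the $H^s$ norm of $a_1$ outside $\Omega_{1/\eps_1}$ is $o(1)$. Applying~\eqref{eq:energy} to~\eqref{eq:b} and using~\eqref{eq:steady}, we get
\[
\frac{d}{dt}\|b\|_s\le C_2\|b\|_s+o(1),
\]
where $C_2$ depends only on $h_1,\dots,h_N$. Since $\Lambda$ is fixed, $\|b\|_s=o(1)$. Therefore the maximal subinterval is all of $[0,\Lambda]$. Estimate~\eqref{eq:Ma} follows from (F1).

It remains to bound the pressure gradient, $\nabla p=-(I-\PP)(a\cdot\nabla a)$. Since $\dv(z\cdot\nabla z)=\operatorname{tr}(Dz\,Dz)$, we have $\|(I-\PP)(z\cdot\nabla z)\|_s\le C\|z\|_s^2$. The fields $A\cdot\nabla z$ and $z\cdot\nabla A$ have the same divergence, and $\|z\cdot\nabla A\|_s=o(1)$. With~\eqref{eq:steady}, this gives
\[
\|\nabla p\|_s\le C\|z\|_s^2+o(1)\le C\rho^2/\Lambda^2 .
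\]
On $\Omega_3$ we have $\ddot Y_t=-\nabla p\circ Y_t$ and $\dot Y_0=v/\Lambda$. Two integrations in time and (F1) yield the last claim.
\end{proof}

\subsection{The interval $[\Lambda,T]$}
We now construct an approximate solution. Let $\sigma_0=0$. For $t=\Lambda+j-1+\tau$, with $0\le\tau\le1$, define inductively
\[
\sigma(t)=\Psi^j_{\tau\sharp}(\sigma_{j-1}+A_j),\qquad \sigma_j=\Psi^j_{1\sharp}(\sigma_{j-1}+A_j),\qquad \alpha(t)=\sigma(t)+\sum_{l>j}A_l .
\]
Thus the jets that have been activated are transported, and the others do not move. The field $\alpha$ is continuous in $t$, and $\sigma_j\in C_c^\infty$ depends only on $\eps_1,\dots,\eps_j$. The maps $\Psi^j_\tau-\id$, $|\tau|\le1$, are bounded in every $W^{k,\infty}$ independently of the parameters. Hence so is $\alpha$.

\begin{lem}\label{lem:approx}
On the $j$-th interval,
\begin{equation}\label{eq:walpha}
\Big\|\TT_{B_j}\alpha-W_j-\sum_{l>j}c_{jl}A_l\Big\|_s=o(1),
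\end{equation}
where $c_{jl}\in\{1,\eps_j^2\}$ is the diagonal entry of $B_j$ in position $i_l$. The residual of $\alpha$ for the pair $(B,0)$ is $o(1)$ in $H^s$.
\end{lem}

\begin{proof}
For fixed $\eps_1,\dots,\eps_{j-1}$, the fields $\Psi^j_{\tau\sharp}\sigma_{j-1}$ are bounded in $C^\infty$ and supported in a fixed ball. So they form a precompact subset of $H^s$, and their images under $\TT_{B_j}$ tend to zero with $\eps_j$, by part (4) of Lemma~\ref{lem:jet}. The term $\Psi^j_{\tau\sharp}A_j$ is handled by part (3), and the terms $A_l$ with $l>j$ by part (2). This proves~\eqref{eq:walpha}.

Since $\curl\alpha$ is bounded in $W^{s,\infty}$, it follows from~\eqref{eq:walpha} and~\eqref{eq:cartan} that the residual is, up to $o(1)$,
\[
\PP\Big(\sum_{l>j}c_{jl}\curl\sigma\times A_l+\sum_{l>j}\curl A_l\times W_j+\sum_{l,m>j}c_{jm}\curl A_l\times A_m\Big).
\]
Once $\eps_1,\dots,\eps_j$ are fixed, the support of $A_l$ tends to infinity as $\eps_l\to0$. So the first sum vanishes for small parameters, and the second one is $o(1)$ because $W_j\in H^s$. In the third sum only the terms with $l=m$ remain, and $\PP(\curl A_l\times A_l)=\PP(A_l\cdot\nabla A_l)$ is $o(1)$.
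\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We apply Lemma~\ref{lem:stability} to $\alpha$ on $[\Lambda,T]$, with $k=s$. By~\eqref{eq:walpha} and the bounds on $\alpha$, its constant $C_1$ depends only on $h_1,\dots,h_N$. By Lemmas~\ref{lem:jet}, \ref{lem:long} and~\ref{lem:approx}, we have $d\le3\rho/\Lambda+o(1)\le1/\Lambda$. Hence, if $\Lambda\ge C_1$, the solution exists up to time $T$ and $\|a-\PP\alpha\|_s\le C_1/\Lambda$. In particular it is bounded in $H^s$ uniformly in $v$. By~\eqref{eq:walpha}, for any fixed ball $\Omega'$,
\[
\|w-f_je_{i_j}\|_{s,\Omega'}\le C_1/\Lambda+o(1)\qquad\text{on the $j$-th interval.}
\]

The flow from $\Lambda$ to $T$ of the field which equals $f_je_{i_j}$ on the $j$-th interval is $S$. Let $Y_t'=Y_t\circ Y_\Lambda^{-1}$. By (F2) and~\eqref{eq:S}, if $\Lambda$ is large enough then
\[
\|\varphi^{-1}\circ Y_T'-\id\|_{s,\Omega_4}\le\rho^2,
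\]
and $|(DY_t')^{-1}|$ is bounded on $\Omega_4$ by a constant that depends only on the shears. We have
\[
\varphi^{-1}\circ Y_T-\id-v=(\varphi^{-1}\circ Y_T'-\id)\circ Y_\Lambda+(Y_\Lambda-\id-v),
\]
so~\eqref{eq:Mb} follows from Lemma~\ref{lem:long} and the chain rule. The integral in~\eqref{eq:Mc} is bounded by a constant that depends only on the shears, so~\eqref{eq:Mc} also holds for $\Lambda$ large. None of these conditions on $\Lambda$ involves the $\eps_j$, which we choose last.
\end{proof}

\section{Derivatives of arbitrarily high order}\label{sec:high}

Here we prove Theorem~\ref{thm:high}. In this section $\|\cdot\|$ is the norm of $L^2(\Omega_3)$. We fix $\psi\in C_c^\infty(\Omega_3)$ with $0\le\psi\le1$ and $\psi=1$ on $\Omega_2$.

\begin{lem}\label{lem:garding}
Let $G\ge\nu^{-1}I$ be a field of symmetric matrices on $\Omega_3$. For every smooth vector field $H$,
\[
\|\psi\nabla H\|\le\nu\|\psi\curl(GH)\|+C_G\big(\|H\|+\|\dv H\|\big),
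\]
where $C_G$ depends only on upper bounds for $\nu$ and for the $C^1$ norm of $G$.
\end{lem}

\begin{proof}
Let $\tilde H=\psi H$. Integration by parts gives
\[
\int\nabla(G\tilde H):\nabla\tilde H=\int\curl(G\tilde H)\cdot\curl\tilde H+\int\dv(G\tilde H)\,\dv\tilde H .
\]
The left side is at least $\nu^{-1}\|\nabla\tilde H\|^2-C_G\|\tilde H\|\|\nabla\tilde H\|$. Both $\|\curl\tilde H\|$ and $\|\dv\tilde H\|$ are at most $\|\nabla\tilde H\|$. So the right side is at most
\[
\big(\|\curl(G\tilde H)\|+C_G\|\dv\tilde H\|+C_G\|\tilde H\|\big)\|\nabla\tilde H\| .
\]
We divide by $\|\nabla\tilde H\|$ and commute $\psi$ with the derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $J=DX_t$, $G=J^\top J$, $\nu(t)=\sup_{\Omega_3}|J^{-1}|^2$ and $\omega=\curl u(0)$. By~\eqref{eq:hyp}, $\int_0^T\nu\le2\Lambda$. Fix a multi-index $\kappa$ with $|\kappa|=k-1$, and put
\[
Z=J^{-1}\partial^\kappa X_t,\qquad m=\|\nabla\partial^\kappa v\|=\|\curl\partial^\kappa v\| .
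\]
Note that $Z(0)=0$. We write $\mathcal R$ for any term with $\int_0^T\|\mathcal R\|\,dt\le C_k$, where $C_k$ is a constant as in the statement. Both $Z$ and $\dot Z$ are of this kind.

\emph{First step. The equations for $Z$.} The Cauchy invariants and the incompressibility condition read
\[
\sum_{i=1}^3\nabla\dot X_i\times\nabla X_i=\omega,\qquad \det J=1,
\]
where now $X_i$ denotes a component. We apply $\partial^\kappa$ to both identities. Consider a term in which the derivatives do not all fall on the same factor. One factor carries at most $k-2$ of them, and each of the others at most $(k-1)/2\le k-4$. We estimate the former in $L^2$ and the others in $L^\infty$. So these terms are of type $\mathcal R$, and so are the time derivatives of those coming from the determinant.

By the Piola identity, the remaining part of $\partial^\kappa\det J$ is $\dv Z$. Hence $\dv Z=\mathcal R$ and $\dv\dot Z=\mathcal R$. The remaining part of the first identity is the curl of
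\[
J^\top\partial^\kappa\dot X-\dot J^\top\partial^\kappa X=G\dot Z+(J^\top\dot J-\dot J^\top J)Z=G\dot Z+\omega\times Z .
\]
Since $\curl(\omega\times Z)=\omega\dv Z+Z\cdot\nabla\omega-\omega\cdot\nabla Z$, we conclude that
\begin{equation}\label{eq:Z}
\curl(G\dot Z)=\Lambda^{-1}\curl\partial^\kappa v+\omega\cdot\nabla Z+\mathcal R .
\end{equation}

\emph{Second step. The estimates.} By Lemma~\ref{lem:garding}, \eqref{eq:Z} and~\eqref{eq:hyp},
\[
\|\psi\nabla\dot Z\|\le\frac{\nu}{\Lambda}\big(m+\delta\|\psi\nabla Z\|\big)+\ell(t),\qquad \int_0^T\ell\le C_k .
\]
Gronwall's inequality gives $\|\psi\nabla Z\|\le Cm+C_k$ on $[0,T]$. The last hypothesis in~\eqref{eq:hyp} then implies
\begin{equation}\label{eq:late}
\int_\Lambda^T\|\psi\nabla\dot Z\|\,dt\le C\delta m+C_k .
\end{equation}
For $t\le\Lambda$ we apply Lemma~\ref{lem:garding} to $H=\dot Z-\Lambda^{-1}\partial^\kappa v$. By~\eqref{eq:Z},
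\[
\curl(GH)=\Lambda^{-1}\curl\big((I-G)\partial^\kappa v\big)+\omega\cdot\nabla Z+\mathcal R ,
\]
and $|I-G|\le C\delta$. Therefore $\int_0^\Lambda\|\psi\nabla H\|\,dt\le C\delta m+C_k$. Adding~\eqref{eq:late}, we obtain
\[
\|\psi\nabla(Z(T)-\partial^\kappa v)\|\le C\delta m+C_k .
\]

Finally, the chain rule shows that $\nabla\partial^\kappa F$ differs from $(I+DF)\nabla Z(T)$ by products of derivatives of $X_T$ of order at most $k-1$, with bounded coefficients. As in the first step, their norm is at most $C_k$. Since $|DF|\le\delta$, we get $\|\nabla\partial^\kappa(F-v)\|_{0,\Omega_2}\le C\delta m+C_k$.
\end{proof}

\section{The fixed point argument}\label{sec:fixed}

In this section we prove Theorem~\ref{thm:main}. By Lemma~\ref{lem:shears}, we may assume that $\varphi\in\SDiff(\R^3)$. The Euler equations are invariant under separate rescalings of space and time. So we may also assume that $K\subset\Omega_1$, and it is enough to reach $\varphi$ at some time $T>0$.

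\subsection{A divergence-free cutoff}
We use the regularized Poincar\'e operators of Costabel and McIntosh~\cite[Section~3]{CM10}, defined with a smoothing function supported in $\Omega_1$. They are pseudodifferential operators $R_2$ and $R_3$ of order $-1$ such that
\[
f=\curl R_2f+R_3\dv f
\]
for every smooth vector field $f$. For $r\ge1$, the restriction of $R_jf$ to $\Omega_r$ depends only on that of $f$, and $R_j\colon H^k(\Omega_r)\to H^{k+1}(\Omega_r)$ is bounded for every $k$.

Take $\chi\in C_c^\infty(\Omega_2)$ with $\chi=1$ on $\Omega_1$, and define $\Pi f=\curl(\chi R_2f)$. This field is divergence-free and supported in $\Omega_2$, and
\begin{equation}\label{eq:Pi1}
\Pi f=f-R_3\dv f\qquad\text{on }\Omega_1 .
\end{equation}
The operator $\Pi$ has order zero, so its commutator with a derivative of order $k$ has order $k-1$. Hence
\begin{equation}\label{eq:Pi2}
\|\Pi f\|_s\le C\|f\|_{s,\Omega_2},\qquad [\Pi f]_k\le C[f]_k+C_k\|f\|_{k-1,\Omega_2},
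\end{equation}
with $C$ independent of $k$.

Given a solution as in Theorem~\ref{thm:high}, we put $\Gamma=\Pi(v-F)$. By that theorem and~\eqref{eq:Pi2}, there is an absolute constant $\delta_0>0$ such that, if~\eqref{eq:hyp} holds with $\delta=\delta_0$, then
\begin{equation}\label{eq:half}
[\Gamma]_k\le\tfrac12[v]_k+c_k(\NN_k),\qquad k\ge s+1 .
\end{equation}
Here $c_k$ is a positive nondecreasing function that depends only on $k$, $\varphi$, $\Lambda$ and $T$.

\subsection{Choice of the reference flow}
Let $\rho\le\rho_0$ be a small absolute constant, and let $\Lambda$, $T$, $B$ and $A$ be given by Theorem~\ref{thm:model}. We smooth the jumps of $B^{-1/2}$ by interpolating the logarithms of its entries monotonically, over intervals of length $1/n$ contained in $[\Lambda,T]$. We add one more such transition, which ends at the identity at time $T$. Theorem~\ref{thm:reference} with $\eta=1/n$ then gives solutions $U^n$, with flows $\Phi^n$. They satisfy $\Phi^n_T(0)=0$, and $M_n(t)=D\Phi^n_t(0)$ and $\varpi_n=\curl U^n(0,0)$ have the following properties:
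\begin{equation}\label{eq:Mn}
\begin{gathered}
M_n\text{ is bounded in }W^{1,1}(0,T),\qquad M_n\to B^{-1/2}\text{ almost everywhere},\\
M_n\to I\text{ uniformly on }[0,\Lambda]\cup\{T\},\qquad \varpi_n\to0 .
\end{gathered}
\end{equation}

For $R\ge1$, consider the solution $U^{n,R}(t,x)=RU^n(t,x/R)$, whose flow is $\Phi^{n,R}_t(x)=R\Phi^n_t(x/R)$. As $R\to\infty$,
\begin{equation}\label{eq:linear}
\Phi^{n,R}_t(x)-R\Phi^n_t(0)\longrightarrow M_n(t)x\qquad\text{in }C^1([0,T];C^\infty_\loc).
\end{equation}
For fixed $n$, the coefficients that Proposition~\ref{prop:transfer} associates with $U^{n,R}$ form a bounded set. They converge locally, as $R\to\infty$, to the pair $((M_n^\top M_n)^{-1},\varpi_n)$. These pairs form in turn a bounded sequence, which converges to $(B,0)$ in the sense of Lemma~\ref{lem:convergence}.

For $v\in\VV_\rho$, let $w$ and $w^{n,R}$ be the velocities of the solutions with initial value $A+v/\Lambda$, for the pair $(B,0)$ and for the coefficients of $U^{n,R}$ respectively. When the latter exists on $[0,T]$, Proposition~\ref{prop:transfer} gives a smooth solution of the Euler equations with
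\[
u(0)=\bar u+v/\Lambda,\qquad \bar u=U^{n,R}(0)+A\in C_c^\infty,\qquad X_t=\Phi_t^{n,R}\circ Y_t^{n,R}.
\]
Suppose that
\begin{equation}\label{eq:close}
\int_0^T\|w^{n,R}-w\|_s\,dt\le1 .
\end{equation}
By (F1), the sets $Y_t^{n,R}(\Omega_3)$ then lie in a fixed ball, and the quantities $\sup_t\|Y_t^{n,R}\|_{s,\Omega_3}$ and $\int\|\dot Y_t^{n,R}\|_{s,\Omega_3}\,dt$ are bounded independently of $n$, $R$ and $v$. By~\eqref{eq:Mn} and~\eqref{eq:linear}, there are therefore numbers $R_n^*$, and a constant $\NN^*$ \emph{independent of $n$, $R$ and $v$}, such that
\begin{equation}\label{eq:Nstar}
\NN_{s+1}\le\NN^*\qquad\text{whenever $R\ge R_n^*$ and \eqref{eq:close} holds.}
\end{equation}
This allows us to define, before choosing $n$ and $R$,
\[
m_{s+1}=2c_{s+1}(\NN^*),\qquad \KK_{s+1}=\{v\in\VV_\rho:[v]_{s+1}\le m_{s+1}\}.
\]

The set $\KK_{s+1}$ is bounded in $H^{s+1}$ and precompact in $H^s$. We apply Lemma~\ref{lem:convergence} twice, choosing first $n$ large and then $R\ge R_n^*$ large. For all $v\in\KK_{s+1}$, the solution for the coefficients of $U^{n,R}$ then exists on $[0,T]$ and is bounded in $H^s$ uniformly in $v$. Moreover, the integral in~\eqref{eq:close} is as small as we wish. By~\eqref{eq:tame} and (F2), so is $\sup_t\|Y^{n,R}_t-Y_t\|_{s,\Omega_3}$. Using~\eqref{eq:Mn}, \eqref{eq:linear} and $\Phi^n_T(0)=0$, we deduce from~\eqref{eq:Mb} that $F=\varphi^{-1}\circ X_T-\id$ satisfies
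\begin{equation}\label{eq:base}
\|F-v\|_{s,\Omega_3}\le C\rho^2\qquad\text{for all }v\in\KK_{s+1}.
\end{equation}

In the same way, the four hypotheses~\eqref{eq:hyp} hold with $\delta=C\rho$. The first follows from~\eqref{eq:Ma}, and the second from~\eqref{eq:base}. The third holds because $A=0$ on $\Omega_3$ and $\varpi_n\to0$. The fourth follows from~\eqref{eq:Mc}, because $|M_n^{-1}|^2\to|B|$ in $L^1(0,T)$. We require that $C\rho\le\delta_0$. From now on $n$ and $R$ are fixed.

\subsection{The fixed point}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the map $v\mapsto\Gamma(v)=\Pi(v-F)$ on $\KK_{s+1}$. By~\eqref{eq:Pi2} and~\eqref{eq:base}, $\|\Gamma(v)\|_s\le C\rho^2\le\rho$ if $\rho$ is small. By~\eqref{eq:half} and~\eqref{eq:Nstar}, $[\Gamma(v)]_{s+1}\le m_{s+1}$. So $\Gamma$ maps $\KK_{s+1}$ into itself.

Let $k\ge s+2$, and assume that we have a $\Gamma$-invariant set $\KK_{k-1}\subset\KK_{s+1}$ which is bounded in $H^{k-1}$. By~\eqref{eq:tame} and (F1), the quantity $\NN_k$ is bounded on it. We define
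\[
m_k=2\sup_{\KK_{k-1}}c_k(\NN_k),\qquad \KK_k=\{v\in\KK_{k-1}:[v]_k\le m_k\}.
\]
By~\eqref{eq:half}, $\KK_k$ is again invariant. The intersection $\KK$ of all these sets contains $0$. It is a convex compact subset of the Fr\'echet space of smooth fields supported in $\overline\Omega_2$. The map $\Gamma\colon\KK\to\KK$ is continuous, because Lemma~\ref{lem:stability} holds for every $k$. By the Schauder--Tychonoff theorem it has a fixed point $v$.

Since $\dv v=0$, identity~\eqref{eq:Pi1} gives $\Pi v=v$ on $\Omega_1$. Hence the equation $v=\Pi(v-F)$ implies that $\Pi F=0$ on $\Omega_1$, that is,
\[
F=R_3\dv F\qquad\text{on }\Omega_1 .
\]
The map $\id+F=\varphi^{-1}\circ X_T$ preserves volume. Expanding $\det(I+DF)=1$, we see that $\dv F$ is a sum of quadratic and cubic terms in $DF$. By~\eqref{eq:base}, $\|F\|_{s,\Omega_1}\le C\rho$. Therefore
\[
\|F\|_{s,\Omega_1}\le C\|\dv F\|_{s-1,\Omega_1}\le C\rho\,\|F\|_{s,\Omega_1}.
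\]
For $\rho$ small this forces $F=0$ on $\Omega_1$. Thus $X_T=\varphi$ on $K$, and $u(0)=\bar u+v/\Lambda$ belongs to $C_c^\infty(\R^3)$.
\end{proof}

\appendix

\section{Extension and approximation by shears}\label{app}

The following facts are well known (compare~\cite{And90,Tur03}). We include a proof of the version that we use.

\begin{lem}\label{lem:shears}
Let $\varphi$, $Q$ and $K$ be as in Theorem~\ref{thm:main}. Then $\varphi$ coincides on $K$ with an element of $\SDiff(\R^3)$ which is a limit, in $C^\infty_\loc$, of finite compositions of shears. In particular, such compositions are dense in $\SDiff(\R^3)$ for the topology of $C^\infty_\loc$.
\end{lem}

\begin{proof}
Let $x_0$ be the center of $Q$. The maps
\[
\varphi_t(x)=\varphi(x_0)+t^{-1}\big(\varphi(x_0+t(x-x_0))-\varphi(x_0)\big)
\]
extend smoothly to $t=0$. They form a family of volume-preserving embeddings of $Q$, with $\varphi_0$ affine and $\varphi_1=\varphi$. The field $(D\varphi_t)^{-1}\partial_t\varphi_t$ is divergence-free on $Q$. By the Poincar\'e lemma it has a vector potential depending smoothly on $t$. We multiply the potential by a function in $C_c^\infty(Q)$ equal to one near $K$, take the curl, and push the result forward by $\varphi_t$. This gives a divergence-free field $z_t\in C_c^\infty(\R^3)$ whose flow $\Xi_t$ satisfies $\Xi_t\circ\varphi_0=\varphi_t$ on $K$. The required extension is $\Xi_1\circ\varphi_0$.

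Translations and elements of $\mathrm{SL}(3,\R)$ are compositions of shears. Hence so is $\varphi_0$. Expanding $z_t$ in Fourier series on a large cube, we approximate it in $C^\infty_\loc$, uniformly in $t$, by finite sums of fields
\[
c(t)\,b\cos(\xi\cdot x+\theta),\qquad b\cdot\xi=0 .
\]
By the Lie--Trotter formula, the time-one map of such a sum is a $C^\infty_\loc$ limit of compositions of maps $x\mapsto x+c\,b\cos(\xi\cdot x+\theta)$. Each of these is conjugate to a shear by a rotation, and so it is a composition of shears.
\end{proof}

\end{document}
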